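\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amssymb}

\newcommand{\g}{\gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\bR}{\mathbb R}
\newcommand{\bH}{\mathbb H}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\epf}{\qed\medskip}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[ ]{A Generic Converse to the Weyl Embedding Theorem}
\author{Claude}
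\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a generic $C^{m}$ metric on a closed orientable surface has a $C^{k}$ isometric
immersion in $\bR^{3}$ if and only if its Gauss curvature is positive. Here $m \geq 50$ and
$\frac{m}{2}+16 \leq k < m$. Generic non-existence is also proved for immersions in $\bH^{3}$,
and for conformal immersions of prescribed mean curvature in positive genus.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a closed, connected, oriented surface of genus $g$. An immersion
$$F: S \to \bR^{3}$$
determines a metric $\g = F^{*}(g_{Eucl})$ and a second fundamental form $A$, with Gauss
curvature $K = \det A$ and mean curvature $H = \tr A$. Anderson \cite{An} views $(\g, A)$ as Cauchy
data for $F$, and asks which parts of these data can be prescribed. He studies the elliptic
pair $([\g], H)$, where $[\g]$ is the conformal class, after pointing out how little is known
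globally about the most natural choice, the Dirichlet data $\g$. This paper is mainly concerned with the Dirichlet data.

\medskip

{\it Question}. Which metrics on $S$ are induced by immersions in $\bR^{3}$? In particular, is there
an open set of such metrics which does not consist of metrics of positive curvature?

\medskip

Weyl's embedding theorem, proved by Nirenberg \cite{Ni} and Pogorelov \cite{Po}, states that a $C^{m}$ metric
on $S^{2}$ with $K > 0$, $m \geq 5$, is induced by a $C^{m-1}$ embedding, cf.~also \cite[Ch.~9]{HH}.
In the opposite direction, every closed surface in $\bR^{3}$ satisfies $\int K^{+} \geq 4\pi$, which
excludes for instance the metrics close to a flat metric on the torus. Other metrics without isometric
immersions, including metrics on $S^{2}$, were found by Gromov and Rokhlin \cite{GR} and by Greene \cite{Gr}.
Han and Lin \cite{HL} found small perturbations of the standard torus of revolution which have no isometric embedding.
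These results concern special classes of metrics. They leave open the possibility that all metrics near
a typical non-convex surface are realized.

We show that this never happens. Let $Met^{m}(S)$ be the space of $C^{m}$ metrics on $S$, with the
$C^{m}$ topology. A property is {\it generic} if it holds outside a meagre set, i.e.~outside a countable
union of nowhere dense sets.

\begin{theorem}\label{main}
Let $m \geq 50$ and $k \geq \frac{m}{2} + 16$ be integers. The metrics in $Met^{m}(S)$ which are induced by
a $C^{k}$ immersion $S \to \bR^{3}$, and whose curvature is not everywhere positive, form a meagre set.

Hence if $g \geq 1$, a generic $C^{m}$ metric on $S$ has no $C^{k}$ isometric immersion in $\bR^{3}$.
If $g = 0$ and $k < m$, a generic $C^{m}$ metric has such an immersion if and only if $K > 0$.
\end{theorem}

The point is that the immersion may lose almost half of the derivatives of the metric. For $k > m$ the
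result is an easy consequence of the Theorema Egregium, as in \cite[\S 1]{An}. Once a loss of a few
derivatives is allowed, there is no local obstruction at all. Indeed, a generic metric has $dK \neq 0$ where
$K = 0$, and so is locally embeddable near every point, by the classical theory and a theorem of Lin \cite{Li}.
(The smooth metric with no local immersion announced in \cite{OA} is flat to infinite order at a point.)
Thus Theorem \ref{main} is a global result. Some regularity of $F$ must be assumed, since every metric has a
$C^{1}$ isometric immersion, by the theorem of Nash \cite{Na} and Kuiper \cite{Ku}.

The case $g \geq 1$ agrees with a count for polyhedra. A triangulated surface with $v$ vertices has
$3v - 6 + 6g$ edge lengths, but only $3v - 6$ degrees of freedom in $\bR^{3}$. The case $g = 0$ is contrary to
what polyhedra suggest. By Gluck's theorem \cite{Gl}, almost every triangulated sphere in $\bR^{3}$, convex or not,
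is infinitesimally rigid, and so all nearby edge lengths are realized.

Let $Met_{-}^{m}(S)$ be the open set of metrics with $\min K < 0$. For smooth metrics we obtain the following.

\begin{corollary}\label{cor}
Let $m, k$ be as above and $\Lambda < \infty$. Every non-empty open subset of $Met_{-}^{m}(S)$ contains a
$C^{\infty}$ metric which has no isometric immersion $F$ with $\|F\|_{C^{k}} \leq \Lambda$.
\end{corollary}

In particular, there is no non-empty $C^{\infty}$ open set of metrics with $\min K < 0$ on which solutions exist
with tame bounds $\|F\|_{C^{k}} \leq C_{k}(1 + \|\g\|_{C^{k+r}})$; take $m = k + r$ with $k$ large. So no existence
theorem of Nash--Moser type extends Weyl's theorem to such an open set. We do not prove
the analogue of Theorem \ref{main} for $m = k = \infty$, cf.~Remark \ref{half}, and the
constants $50$ and $16$ have not been optimized.

\medskip

The map $F \to \g$ is not Fredholm, so the Sard--Smale theorem \cite{Sm} does not apply to it, and Sard's theorem
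fails for general maps in infinite dimensions \cite{Kp}. Moreover, the linearization can have a kernel \cite{CV},
even one of infinite dimension \cite{GQRZ}. Since only the metric is generic, no
genericity may be assumed of $F$. The main step, in Section 3, is a substitute for Sard's theorem. We perturb the
metric at random on a sequence of scales, and show that the expected number of clusters of approximate solutions
drops whenever one of them has an approximate infinitesimal bending. The use of covering numbers in Sard-type
theorems is due to Yomdin \cite{Yo}; see \cite{LRT} for polynomial maps with finite dimensional target.

In Section 4 we deduce that if an open set of metrics is realized, then the linearized equation is uniformly solvable
along a branch of solutions. For $g \geq 1$ this is excluded by $H^{1}(S, \bR) \neq 0$. For $g = 0$ we move along the
branch so that the second fundamental form strictly increases, and a Riccati inequality forces the inverse of the
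linearization to blow up. The linear theory is collected in Section 2. Section 5 treats
immersions in $\bH^{3}$, and the data $([\g], H)$ in positive genus, where the existence question was left open in \cite{An}.

\section{Preliminary Material}

Fix $m, k$ as in Theorem \ref{main}, so that $k \geq 41$. Fix a smooth metric $\g_{0}$ on $S$, with area form
$\omega$ and $L^{2}$ product $\la \cdot, \cdot \ra$. On functions and tensors we use the Sobolev spaces $H^{s}$, with norms
$\|u\|_{s} = \|(1 + \nabla_{0}^{*}\nabla_{0})^{s/2}u\|_{L^{2}}$. Let $\pi_{\mu}$ be the projection onto the sum of the eigenspaces
of $(1 + \nabla_{0}^{*}\nabla_{0})^{1/2}$ with eigenvalue at most $\mu$. Its rank is at most $C\mu^{2}$, and for $s \leq s'$,
\begin{equation}\label{proj}
\|\pi_{\mu}u\|_{s'} \leq \mu^{s'-s}\|\pi_{\mu}u\|_{s}, \qquad \|u - \pi_{\mu}u\|_{s} \leq \mu^{s-s'}\|u\|_{s'}.
\end{equation}
We also use the interpolation inequalities, the embedding $H^{s+2} \subset C^{s}$, and the continuity of
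multiplication $H^{s} \times H^{t} \to H^{t}$ for $s \geq 2$, $|t| \leq s$.

Choose $p_{0} \in S$ and a $\g_{0}$-orthonormal basis $\xi_{1}, \xi_{2}$ of $T_{p_{0}}S$. Let $\cX$ be the space of
{\it based} maps $F = (F^{1}, F^{2}, F^{3}) \in H^{3}(S, \bR^{3})$, defined by the six linear conditions
\begin{equation}\label{based}
F(p_{0}) = 0, \qquad dF^{2}(\xi_{1}) = dF^{3}(\xi_{1}) = dF^{3}(\xi_{2}) = 0.
\end{equation}
Every immersion is congruent to a based one. Set $\Pi(F) = F^{*}(g_{Eucl})$ and, for $\Lambda \geq 1$,
$$\cK = \cK(\Lambda) = \{F \in \cX : \|F\|_{k} \leq \Lambda, \ \Pi(F) \geq \Lambda^{-1}\g_{0}\}.$$
This is a compact subset of $\cX$. Distances in $\cK$ are always measured in $H^{3}$. In Sections 2 and 3, the
positive constants $c, C$ depend only on $(S, \g_{0})$, $k$ and $\Lambda$. We will prove:

\begin{theorem}\label{red}
The set $\Pi(\cK)$ contains no non-empty open subset of $Met_{-}^{m}(S)$.
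\end{theorem}

This implies Theorem \ref{main}. Indeed $\Pi(\cK)$ is compact in $H^{2}$, so it meets $Met^{m}(S)$ in a closed set.
Every metric induced by a $C^{k}$ immersion lies in $\Pi(\cK(\Lambda))$ for some integer $\Lambda$. Finally, the closed set
$\{\min K = 0\}$ has empty interior, because of the formula
\begin{equation}\label{conf}
K_{e^{2t\varphi}\g} = e^{-2t\varphi}(K_{\g} - t\Delta_{\g}\varphi).
\end{equation}
Corollary \ref{cor} follows too. One may shrink the given open set $U$ so that its metrics are uniformly bounded below.
For any $\Lambda'$, the set $U \setminus \Pi(\cK(\Lambda'))$ is open and non-empty, so it contains smooth metrics.

\medskip

For an $\bR^{3}$-valued 1-form $\alpha$, let $dF \odot \alpha$ be the symmetric form
$(X, X') \to dF(X) \cdot \alpha(X') + dF(X') \cdot \alpha(X)$. The linearization of $\Pi$ is $L_{F}Z = dF \odot dZ$.
Since $\Pi$ is quadratic,
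\begin{equation}\label{taylor}
\|\Pi(F') - \Pi(F) - L_{F}(F' - F)\|_{2} \leq C\|F' - F\|_{3}^{2}.
\end{equation}

We study $L_{F}$ through the classical rotation field, cf.~\cite[Ch.~12]{Sp}. Let $F \in \cK$ and $\g = \Pi(F)$.
For a symmetric form $h$, put $\hat h = \frac{1}{2}dF \circ \g^{-1}h$, so that $dF \odot \hat h = h$. At each point, the
kernel of $\alpha \to dF \odot \alpha$ is 3-dimensional and consists of the forms $R \times dF$, $R \in \bR^{3}$.
So each $\alpha$ has a unique decomposition
\begin{equation}\label{dec}
\alpha = R \times dF + \hat h, \qquad h = dF \odot \alpha.
\end{equation}
The pointwise isomorphism $\alpha \to (R, h)$ and its inverse have coefficients bounded in $H^{k-1}$, uniformly on $\cK$.

For any $C^{2}$ map $F$, define an operator $D_{F}$ on maps $R: S \to \bR^{3}$ by
$$(D_{F}R)\,\omega = d(R \times dF) = dR \times dF.$$
Here $(dR \times dF)(e_{1}, e_{2}) = R_{1} \times F_{2} - R_{2} \times F_{1}$, where subscripts denote derivatives along
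$e_{1}, e_{2}$. The operator $D_{F}$ is linear in $F$ and annihilates constants. Stokes' theorem for the 1-form
$\det(R', R, dF)$ gives
\begin{equation}\label{sym}
\la D_{F}R, R'\ra = \la R, D_{F}R'\ra, \qquad R, R' \in H^{1}.
\end{equation}
This is the symmetry of mixed volumes, which has been used in rigidity theory since Blaschke and Weyl, cf.~\cite{Iz}.
For an immersion $F$, let $N$ be the oriented unit normal, with $dN = dF \circ A$. If $R = dF(X) + \rho N$, then
$dR = dF \circ (\nabla X + \rho A) + (d\rho - A(X, \cdot))N$, and hence
\begin{equation}\label{DF}
dR \times dF = \big[(\operatorname{div} X + H\rho)N + dF(AX - \nabla \rho)\big]\,dV_{\g}.
\end{equation}

The first lemma converts an approximate kernel of $L_{F}$ into an approximate cokernel. It is a quantitative
form of the classical passage from an infinitesimal bending to a stress.

\begin{lemma}\label{stress}
For $F \in \cK$ there is a linear map $Z \to \sigma_{Z}$, from $\cX$ to symmetric forms on $S$, such that for $Z, Z' \in \cX$,
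\begin{align}
\|\sigma_{Z}\|_{s-2} &\leq C\|Z\|_{s}, \qquad s = 3, k, \label{s1}\\
\|Z\|_{3} &\leq C(\|\sigma_{Z}\|_{1} + \|L_{F}Z\|_{2}), \label{s2}\\
|\la \sigma_{Z}, L_{F}Z'\ra| &\leq C\|L_{F}Z\|_{2}\|Z'\|_{3}. \label{s3}
\end{align}
\end{lemma}

\pf Write $dZ = R \times dF + \hat h$, with $h = L_{F}Z$. Applying $d$ gives $dR \times dF = -d\hat h$, so
\begin{equation}\label{DR}
\|D_{F}R\|_{1} \leq C\|h\|_{2}.
\end{equation}
Define $\sigma_{Z}$ by requiring $(\sigma_{Z} \cdot h')\,\omega = dR \wedge \hat h'$ for all symmetric forms $h'$.
The product on the left is that of $\g_{0}$, and the wedge on the right uses the dot product of $\bR^{3}$.
Then \eqref{s1} is clear. For any $\alpha' = R' \times dF + \hat h'$,
\begin{equation}\label{pair}
dR \wedge \alpha' = (\sigma_{Z} \cdot h' - R' \cdot D_{F}R)\,\omega.
\end{equation}
If $\alpha' = dZ'$, the left side is exact. So $\la \sigma_{Z}, L_{F}Z'\ra = \la R', D_{F}R\ra$, which gives \eqref{s3}.

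The wedge pairing is non-degenerate, so \eqref{pair} determines $dR$ pointwise from $\sigma_{Z}$ and $D_{F}R$.
By \eqref{DR}, $\|dR\|_{1} \leq C(\|\sigma_{Z}\|_{1} + \|h\|_{2})$. At $p_{0}$ one has $dF(\xi_{1}) = (x, 0, 0)$ and
$dF(\xi_{2}) = (y, z, 0)$, with $|x|, |z| \geq \Lambda^{-1/2}$. The three components of $R \times dF$ corresponding to
\eqref{based} are
\begin{equation}\label{tri}
xR^{3}, \qquad -xR^{2}, \qquad zR^{1} - yR^{2}.
\end{equation}
As $Z$ is based, it follows that $|R(p_{0})| \leq C|h(p_{0})| \leq C\|h\|_{2}$. This bounds $\|R\|_{2}$, hence
$\|dZ\|_{2}$, and \eqref{s2} follows since $Z(p_{0}) = 0$.
\epf

The next three lemmas are needed only when $g = 0$. The variation of the second fundamental form of $F$, in the
direction of a map $Y: S \to \bR^{3}$, is the symmetric form
$$A'_{Y} = -N \cdot \nabla^{2}Y,$$
where $\nabla$ is the connection of $\g = \Pi(F)$. It is unchanged when an infinitesimal rigid motion is added to $Y$.

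\begin{lemma}\label{incr}
Suppose $F \in \cK$ and $dK \neq 0$ wherever $K = 0$. Then there is $Y \in \cX \cap H^{k}$ such that $A'_{Y}$ is
positive definite on $S$.
\end{lemma}

\pf Let $T = H\nabla K$ and $Y = N + \delta\, dF(T)$. Then $A'_{Y} = A^{2} + \delta\cL_{T}A$. For a unit vector $X$,
one has $A^{2}(X, X) = |AX|^{2} > 0$ unless $AX = 0$. If $AX = 0$, then $K = 0$ at that point, and differentiating
$K = \det A$ gives $dK = H(\nabla A)(X, X)$. Thus $H \neq 0$ there, and
$$(\cL_{T}A)(X, X) = (\nabla_{T}A)(X, X) = |\nabla K|^{2} > 0.$$
By compactness of the unit tangent bundle, $A'_{Y} > 0$ for small $\delta > 0$. This persists when $Y$ is replaced by a
$C^{2}$ close smooth map. By \eqref{tri}, one may then add an infinitesimal rigid motion to make $Y$ based.
\epf

\begin{lemma}\label{mult}
Suppose $F \in \cK$, $\|Y\|_{C^{2}} \leq b$ and $A'_{Y} \geq b^{-1}\g_{0}$. Then for all $R \in H^{1}$,
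$$\la D_{Y}R, R\ra \geq c'\|R\|_{0}^{2} - C'(\|R \cdot N\|_{0}^{2} + \|D_{F}R\|_{0}^{2}),$$
where $c', C' > 0$ depend only on $\cK$ and $b$.
\end{lemma}

\pf We use a multiplier, in the manner of Friedrichs \cite{Fr}. Define $C^{1}$ fields of $3 \times 3$ matrices $P$, $B$ by
$$P\,dF = dY, \qquad PN = 0, \qquad B = \tfrac{1}{2}(\tr P)I - P.$$
Then $P = (\tr B)I - B$. The identity $\det(Bu, v, w) + \det(u, Bv, w) = \det(u, v, Pw)$ gives
$$d\big(\det(BR, R, dF)\big) = \det((dB)R, R, dF) + 2\det(BR, dR, dF) - \det(R, dR, dY).$$
Integrating,
\begin{equation}\label{mi}
\la D_{Y}R, R\ra = \int_{S}\det((dB)R, R, dF) + 2\la D_{F}R, BR\ra.
\end{equation}
The integrand is a quadratic form in $R$ with bounded coefficients. We evaluate it on a tangent vector
$R = F_{1}$, where $e_{1}, e_{2}$ is an oriented $\g$-orthonormal basis. The result is
$$\det(B_{1}F_{1}, F_{1}, F_{2}) = N \cdot B_{1}F_{1} = -N \cdot P_{1}F_{1}.$$
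Since $\nabla^{2}F$ is normal and $PN = 0$, differentiating $P\,dF = dY$ gives $P_{1}F_{1} = \nabla^{2}Y(e_{1}, e_{1})$.
So on tangent vectors the integrand equals $A'_{Y}\,dV_{\g}$. The result follows from \eqref{mi} and the Cauchy--Schwarz inequality.
\epf

Means of functions on $S$ are always taken with respect to $\omega$.

\begin{lemma}\label{quasi}
If $F \in \cK$ has $K < 0$ at some point, then there is no constant $C'$ such that
$\|R\|_{0} \leq C'\|D_{F}R\|_{0}$ for all $R \in H^{1}$ of mean zero.
\end{lemma}

\pf Suppose $K(p) < 0$, and let $J$ be the rotation by $\pi/2$ for $\g$. Choose a smooth function $\psi$ such that
$J\nabla\psi(p)$ is a non-zero null vector of $A$. Then $(AJ - \beta)\nabla\psi = 0$ at $p$, for some $\beta \in \bR$.
Let $\chi \not\equiv 0$ be a cutoff function supported near $p$, and set
$$f = \lambda^{-1}\chi\sin(\lambda\psi), \qquad R_{\lambda} = dF(J\nabla f) + \beta fN.$$
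As $\lambda \to \infty$, the mean of $R_{\lambda}$ tends to $0$, and $\|R_{\lambda}\|_{0}$ has a positive limit.
Since $\operatorname{div} J\nabla f = 0$, \eqref{DF} gives
$$\limsup_{\lambda \to \infty}\frac{\|D_{F}R_{\lambda}\|_{0}}{\|R_{\lambda}\|_{0}} \leq
C\sup_{\operatorname{supp}\chi}\frac{|(AJ - \beta)\nabla\psi|}{|\nabla\psi|}.$$
The right side tends to $0$ as the support of $\chi$ shrinks to $p$.
\epf

\section{Regular Values}

In this section we find metrics over which {\it every} solution in $\cK$ is infinitesimally rigid, with a uniform
estimate. Set
$$M = 2k - 18, \qquad \theta = \frac{k - 10}{2k - 26}.$$
Note that $M \geq m + 2$ and $\theta > \frac{1}{2}$. By a {\it smooth ball} we mean the set of all $C^{\infty}$ symmetric forms
in an open ball of $H^{M}$.

\begin{proposition}\label{sard}
Every non-empty open set $U \subset Met^{m}(S)$ contains a smooth ball $\cU$ with the following property.
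There is a constant $C_{1}$ such that, whenever $F \in \cK$ and $\Pi(F) \in \cU$,
\begin{equation}\label{tame}
\|Z\|_{3} \leq C_{1}\|L_{F}Z\|_{2}^{\theta} \qquad \text{for all } Z \in \cX \text{ with } \|Z\|_{k} \leq 4\Lambda.
\end{equation}
\end{proposition}

We first fix the scales. Let $n = k - 4 \geq 37$ and $a = n/(n-6) \in (1, 2)$. Put $\mu_{j} = 2^{a^{j}}$ and
$\e_{j} = \mu_{j}^{-(n-6)}$. Then
\begin{equation}\label{scales}
\e_{j+1} = \e_{j}^{a} = \mu_{j}^{-n}, \qquad \e_{j}^{2} = \mu_{j}^{2-M}, \qquad \e_{j-1}^{2} = \mu_{j}^{-(2n - 24 + 72/n)}.
\end{equation}
Let $B_{j}$ be the finite dimensional ball of symmetric forms
$$B_{j} = \{\zeta = \pi_{\mu_{j}}\zeta : \|\zeta\|_{2} \leq \tfrac{1}{2}\e_{j-1}^{2}\},$$
with its uniform probability measure $\mathbb P$. Define sets of approximate solutions by
$$\cS_{j}(\g) = \{F \in \cK : \|\Pi(F) - \g\|_{2} \leq \e_{j-1}^{2}\}.$$
For $j$ large, $\e_{j}^{2} \leq \frac{1}{2}\e_{j-1}^{2}$, and so
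\begin{equation}\label{nest}
\cS_{j+1}(\g + \zeta) \subset \cS_{j}(\g) \qquad \text{for all } \zeta \in B_{j}.
\end{equation}

Let $T \subset \cK$ have diameter at most $\e_{j}$, and let $F \in T$. For a fixed $\g$, put
$T_{\zeta} = T \cap \cS_{j+1}(\g + \zeta)$. Consider the quadratic form on $\cX \cap H^{k}$ given by
$$q_{j,F}(Z) = \e_{j}^{-2}\|Z\|_{3}^{2} + \|Z\|_{k}^{2} + \e_{j}^{-4}\|L_{F}Z\|_{2}^{2}.$$
If $F', F'' \in T_{\zeta}$, then \eqref{taylor} gives $\|L_{F}(F' - F'')\|_{2} \leq C\e_{j}^{2}$. Hence there is a
constant $C_{0} \geq 2$, depending only on $\cK$, such that
\begin{equation}\label{diff}
q_{j,F}(F' - F'') \leq C_{0}^{2} \qquad \text{for all } F', F'' \in T_{\zeta}.
\end{equation}

\medskip

{\it Definition}. An immersion $F \in \cK$ is {\it $j$-rigid} if $q_{j,F}(Z) \leq C_{0}^{2}$ implies
$\|Z\|_{3} \leq \frac{1}{4}\e_{j+1}$.

\medskip

If $F$ is $j$-rigid, then by \eqref{diff} each $T_{\zeta}$ has diameter at most $\e_{j+1}$. Otherwise
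$T_{\zeta}$ may split into many pieces of this size. The next lemma shows that this is outweighed by the probability
that $T_{\zeta}$ is empty.

\begin{lemma}\label{step}
The following holds for all $j \geq j_{0}$, where $j_{0}$ depends only on $\cK$. If $F \in T$ is not $j$-rigid, then
there are a closed set $\Omega \subset B_{j}$ and a number $\nu$ with
$$\nu\,\mathbb P(\Omega) \leq \tfrac{1}{2},$$
such that $T_{\zeta}$ is empty for $\zeta \notin \Omega$, and is covered by at most $\nu$ sets of diameter at most $\e_{j+1}$
for $\zeta \in \Omega$.
\end{lemma}

\pf Write $q = q_{j,F}$, $\mu = \mu_{j}$, $\e = \e_{j}$ and $\e' = \e_{j+1}$. The inclusion $H^{k} \subset H^{3}$ is compact,
so $\cX \cap H^{k}$ has a $q$-orthogonal basis $v_{1}, v_{2}, \dots$ which is orthonormal in $H^{3}$. Write
$q(v_{i}) = C_{0}^{2}r_{i}^{-2}$, with $r_{i}$ decreasing to $0$. The $r_{i}$ are the semi-axes of the ellipsoid
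$\{q \leq C_{0}^{2}\}$, and
\begin{equation}\label{axes}
r_{i} \leq C_{0}\e, \qquad \|L_{F}v_{i}\|_{2} \leq C_{0}\e^{2}/r_{i}.
\end{equation}
Let $d$ be the number of indices with $r_{i} > \e'/4$. By hypothesis $d \geq 1$. Let $V$ be the span of
$v_{1}, \dots, v_{d}$. None of the constants below depends on $d$.

\smallskip

{\it The covering}. The ellipsoid $\cE = V \cap \{q \leq C_{0}^{2}\}$ contains the ball of radius $\e'/4$ in $V$. Take a maximal
$\e'/4$-separated subset of $\cE$. The open balls of radius $\e'/8$ in $V$ about its points are disjoint and lie in $\frac{3}{2}\cE$.
Comparing volumes, the number of these points is at most
$$\nu = \prod_{i=1}^{d}\frac{12r_{i}}{\e'}.$$
Each point of $\{q \leq C_{0}^{2}\}$ is within $\e'/4$ of $\cE$, and so within $\e'/2$ of one of these points.
By \eqref{diff}, $T_{\zeta}$ lies in a translate of $\{q \leq C_{0}^{2}\}$. This gives the required covering.

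\smallskip

{\it The set $\Omega$}. Let $\sigma_{i} = \sigma_{v_{i}}$, as in Lemma \ref{stress}. If $F' \in T_{\zeta}$, then
$\|\g + \zeta - \Pi(F) - L_{F}(F' - F)\|_{2} \leq C\e^{2}$. Pair this with $\sigma_{i}$. By \eqref{s1}, \eqref{s3} and \eqref{axes},
\begin{equation}\label{slab}
|\la \sigma_{i}, \zeta\ra - \la \sigma_{i}, \Pi(F) - \g\ra| \leq C\e^{3}/r_{i}, \qquad 1 \leq i \leq d.
\end{equation}
Let $\Omega$ be the set of $\zeta \in B_{j}$ satisfying \eqref{slab}.

\smallskip

{\it The measure of $\Omega$}. Let $v \in V$ with $\|v\|_{3} = 1$. Then $q(v) \leq (4C_{0}/\e')^{2}$, so by \eqref{scales},
$$\|v\|_{k} \leq C\mu^{k-4}, \qquad \|L_{F}v\|_{2} \leq C\e^{2}/\e' = C\mu^{12-n}.$$
For $j$ large, \eqref{s2} then gives $\|\sigma_{v}\|_{1} \geq c$. On the other hand, \eqref{proj} and \eqref{s1} give
$$\|\sigma_{v} - \pi_{\mu}\sigma_{v}\|_{1} \leq \mu^{3-k}\|\sigma_{v}\|_{k-2} \leq C\mu^{-1}.$$
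It follows that, for $j$ large,
\begin{equation}\label{low}
\|\pi_{\mu}\sigma_{v}\|_{-2} \geq \mu^{-3}\|\pi_{\mu}\sigma_{v}\|_{1} \geq c\mu^{-3}.
\end{equation}
Give the range of $\pi_{\mu}$ the norm $\|\cdot\|_{2}$, and let $\ell \leq C\mu^{2}$ be its dimension. Map it to $\bR^{d}$ by
$\Theta(\zeta) = (\la \sigma_{i}, \zeta\ra)_{i \leq d}$. By \eqref{low}, the adjoint of $\Theta$ is bounded below by $c\mu^{-3}$.
So $\Theta$ is an orthogonal projection onto a $d$-plane, followed by an isomorphism with Jacobian at least $(c\mu^{-3})^{d}$.

The volumes $b_{i}$ of the Euclidean unit balls satisfy $b_{i-1} \leq \sqrt{i}\,b_{i}$. Hence the orthogonal projection of
$\mathbb P$ to a $d$-plane has density at most $(2\sqrt{\ell}/\e_{j-1}^{2})^{d}$, and $\Theta_{*}\mathbb P$ has density at most
$(C\mu^{4}/\e_{j-1}^{2})^{d}$. By \eqref{slab} and \eqref{scales},
$$\nu\,\mathbb P(\Omega) \leq \prod_{i=1}^{d}\Big(\frac{12r_{i}}{\e'} \cdot \frac{C\mu^{4}}{\e_{j-1}^{2}} \cdot \frac{C\e^{3}}{r_{i}}\Big)
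\leq \big(C\mu^{-2 + 72/n}\big)^{d}.$$
Since $n \geq 37$ and $d \geq 1$, this is at most $\frac{1}{2}$ for $j$ large.
\epf

\noindent{\bf Proof of Proposition \ref{sard}:} Choose a smooth metric $\g_{1} \in U$. Since $m \leq 2k - 32 = 2n - 24$,
each $\zeta \in B_{j}$ satisfies
\begin{equation}\label{sum}
\|\zeta\|_{m+2} \leq \mu_{j}^{m}\e_{j-1}^{2} \leq \mu_{j}^{-72/n}.
\end{equation}
Call $(j, \g)$ a {\it state} if $j \geq j_{0}$ and $\g \in \g_{1} + B_{j_{0}} + \dots + B_{j-1}$. We take $j_{0}$ so large that
\eqref{nest} and Lemma \ref{step} hold, and that $\g \in U$ for every state. This is possible by \eqref{sum}.

Let $\cN(j, \g) \geq 0$ be the least number of sets of diameter at most $\e_{j}$ which cover $\cS_{j}(\g)$. It is finite,
since $\cK$ is compact. Call a state {\it minimal} if it minimizes $\cN$ among all states, with $j$ arbitrary. We claim that
if $(j, \g)$ is minimal, then
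\begin{itemize}
\item[(i)] every $F \in \cS_{j}(\g)$ is $j$-rigid;
\item[(ii)] the state $(j+1, \g + \zeta)$ is minimal for every $\zeta \in B_{j}$.
\end{itemize}

To see this, write $\cS_{j}(\g)$ as a union of $\cN(j, \g)$ non-empty sets $T$ of diameter at most $\e_{j}$. By \eqref{nest}, the
corresponding sets $T_{\zeta}$ cover $\cS_{j+1}(\g + \zeta)$. So $\cN(j+1, \g + \zeta)$ is bounded by a sum with one term for each $T$.
The term is $1$ if all points of $T$ are $j$-rigid, and is $\nu \mathbf 1_{\Omega}(\zeta)$ otherwise. If (i) fails, then by
Lemma \ref{step} the mean of this sum over $B_{j}$ is at most $\cN(j, \g) - \frac{1}{2}$. Then
$\cN(j+1, \g + \zeta) < \cN(j, \g)$ for some $\zeta$, contrary to minimality. So (i) holds. The sum is then identically
$\cN(j, \g)$, which gives (ii).

Fix a minimal state $(j, \g)$. Let $\cU$ be the smooth ball about $\g$ of radius $r \leq \frac{1}{2}\e_{j-1}^{2}$, with $r$ so small
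that $\cU \subset U$. Suppose $F \in \cK$ and $\Pi(F) = \g + h \in \cU$. Then $F \in \cS_{j}(\g)$ and $\pi_{\mu_{j}}h \in B_{j}$.
For $i > j$, \eqref{proj} and \eqref{scales} give
$$\|h - \pi_{\mu_{i-1}}h\|_{2} \leq r\mu_{i-1}^{2-M} \leq \tfrac{1}{2}\e_{i-1}^{2}.$$
Hence $(\pi_{\mu_{i}} - \pi_{\mu_{i-1}})h \in B_{i}$ and $F \in \cS_{i}(\g + \pi_{\mu_{i-1}}h)$. By (ii), all the states
$(i, \g + \pi_{\mu_{i-1}}h)$ with $i > j$ are minimal. By (i), $F$ is $i$-rigid for every $i \geq j$.

Now let $Z \in \cX$ with $0 < \|Z\|_{k} \leq \e_{j}$. Choose $i \geq j$ with $\e_{i+1} < \|Z\|_{3} \leq \e_{i}$, and let
$Z' = \e_{i+1}Z/\|Z\|_{3}$. Since $F$ is $i$-rigid, $q_{i,F}(Z') > C_{0}^{2} \geq 4$. The first two terms of $q_{i,F}(Z')$
are each at most $1$, so $\|L_{F}Z'\|_{2} \geq \e_{i}^{2}$. Therefore
$$\|L_{F}Z\|_{2} \geq \e_{i}^{2-a}\|Z\|_{3} \geq \|Z\|_{3}^{3-a}.$$
Since $3 - a = 1/\theta$, rescaling $Z$ gives \eqref{tame}.
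\epf

\section{Solvability of the Linearized Equation}

In this section we prove Theorem \ref{red}. Suppose to the contrary that $\Pi(\cK)$ contains a non-empty open set
$U \subset Met_{-}^{m}(S)$. Let $\cU \subset U$ be given by Proposition \ref{sard}. Constants may now depend also on $C_{1}$. Put
$\kappa = (k-4)/(k-3)$, so that $\|Z\|_{4} \leq \|Z\|_{3}^{\kappa}\|Z\|_{k}^{1-\kappa}$, and note that
\begin{equation}\label{tk}
2\theta\kappa = \frac{(k-10)(k-4)}{(k-13)(k-3)} > 1.
\end{equation}
We first construct a differentiable branch of solutions.

\begin{lemma}\label{branch}
There are a smooth ball $\cU' \subset \cU$, with smooth center $\g_{*}$ and radius $3r$, and a map $\Phi: \cU' \to \cK$ with
$\Pi \circ \Phi = id$, such that the following hold.
\begin{itemize}
\item[(i)] Zero is a regular value of the curvature of $\g_{*}$.
\item[(ii)] If $\g, h$ are smooth, with $\|\g - \g_{*}\|_{M} \leq r$ and $\|h\|_{M} \leq r$, then the curve $F_{t} = \Phi(\g + th)$,
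$|t| \leq 1$, is $C^{1}$ in $H^{4}$. Its derivative $\dot F_{t} \in \cX$ satisfies
\begin{equation}\label{vel}
L_{F_{t}}\dot F_{t} = h, \qquad \|\dot F_{t}\|_{4} \leq C\|h\|_{2}^{\theta\kappa}.
\end{equation}
\end{itemize}
\end{lemma}

\pf Let $F, F' \in \cK$ have metrics in $\cU$. By \eqref{tame} and \eqref{taylor},
$$\|F' - F\|_{3}^{1/\theta} \leq C\|\Pi(F') - \Pi(F)\|_{2} + C\|F' - F\|_{3}^{2}.$$
Since $1/\theta < 2$, there is $r_{0} > 0$ such that $\|F' - F\|_{3} \leq r_{0}$ implies
\begin{equation}\label{hold}
\|F' - F\|_{3} \leq C\|\Pi(F') - \Pi(F)\|_{2}^{\theta}.
\end{equation}
Write $\cK$ as a finite union of compact sets of diameter at most $r_{0}$. Their images cover $\cU$, and meet it in
relatively closed sets for the $H^{M}$ topology. So the image of one of them, say $\cK'$, contains a smooth ball $\cU' \subset \cU$.
By \eqref{hold}, each $\g \in \cU'$ has exactly one preimage $\Phi(\g)$ in $\cK'$.

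Take any $\g \in \cU'$. Since its curvature is not identically zero, there is a smooth $\varphi$ with $\Delta_{\g}\varphi = 1$ near
$\{K = 0\}$. If $t$ is a small regular value of $K$, then by \eqref{conf} the metric $\g_{*} = e^{2t\varphi}\g$ lies in $\cU'$ and satisfies (i).
Replace $\cU'$ by a smooth ball of small radius $3r$ about $\g_{*}$.

For (ii), divide $[-1, 1]$ into intervals of length $2^{-l}$, $l \geq 0$. Let $w_{l}$ be the largest $H^{3}$ norm of an increment of
$F_{t}$ over one of these intervals. By \eqref{hold},
\begin{equation}\label{wl}
w_{l} \leq C(2^{-l}\|h\|_{2})^{\theta}.
\end{equation}
At an interior division point $t$, put $Z_{\pm} = F_{t \pm 2^{-l}} - F_{t}$. Since $\Pi(F_{t})$ is affine in $t$, \eqref{taylor} gives
$\|L_{F_{t}}(Z_{+} + Z_{-})\|_{2} \leq Cw_{l}^{2}$. By \eqref{tame} and interpolation,
\begin{equation}\label{second}
\|Z_{+} + Z_{-}\|_{3} \leq Cw_{l}^{2\theta}, \qquad \|Z_{+} + Z_{-}\|_{4} \leq Cw_{l}^{2\theta\kappa}.
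\end{equation}
Apply the first inequality at the midpoints of the intervals of level $l - 1$. There $\|Z_{+} - Z_{-}\|_{3} \leq w_{l-1}$, so
$$w_{l}(1 - Cw_{l}^{2\theta - 1}) \leq \tfrac{1}{2}w_{l-1}.$$
By \eqref{wl}, $\sum_{l} Cw_{l}^{2\theta-1} \leq \frac{1}{2}$ if $r$ is small. Hence $w_{l} \leq 2^{1-l}w_{0}$ for all $l$.

Let $G_{l}$ be the derivative of the piecewise linear interpolant of $F_{t}$ at level $l$. It is a step function with values in $H^{4}$.
By \eqref{second}, both the jumps of $G_{l}$ and the difference $G_{l} - G_{l-1}$ are bounded in $H^{4}$ by
$C2^{l}(2^{-l}w_{0})^{2\theta\kappa}$. These bounds are summable, by \eqref{tk}. So $G_{l}$ converges uniformly to a continuous
function, which is the derivative of $F_{t}$. As $\|G_{0}\|_{4} \leq Cw_{0}^{\kappa}$, we obtain
$\|\dot F_{t}\|_{4} \leq Cw_{0}^{\kappa} \leq C\|h\|_{2}^{\theta\kappa}$. Differentiating $\Pi(F_{t}) = \g + th$ gives the equation in \eqref{vel}.
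\epf

\begin{proposition}\label{solve}
Let $F = \Phi(\g)$, where $\|\g - \g_{*}\|_{M} \leq r$.
\begin{itemize}
\item[(i)] For each $h \in H^{k-8}$ there is a unique $Z \in \cX$ with $L_{F}Z = h$, and $\|Z\|_{4} \leq C\|h\|_{k-8}$.
\item[(ii)] Each $\bR^{3}$-valued 1-form $\alpha \in H^{k-8}$ can be written as $\alpha = dZ + R \times dF$, where
$\|R\|_{3} \leq C\|\alpha\|_{k-8}$.
\item[(iii)] For each $u \in H^{k-8}(S, \bR^{3})$ of mean zero there is a unique $R \in H^{1}$ of mean zero with $D_{F}R = u$,
and $\|R\|_{3} \leq C\|u\|_{k-8}$. Moreover, every $R \in H^{1}$ of mean zero satisfies
\begin{equation}\label{dual}
\|R\|_{8-k} \leq C\|D_{F}R\|_{0}.
\end{equation}
\end{itemize}
\end{proposition}

\pf For smooth $h \neq 0$, apply \eqref{vel} to $rh/\|h\|_{M}$ at $t = 0$. This gives $Z \in \cX$ with
$$L_{F}Z = h, \qquad \|Z\|_{4} \leq C\|h\|_{2}^{\theta\kappa}\|h\|_{M}^{1 - \theta\kappa}.$$
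For general $h$, apply this to each $h_{l} = (\pi_{2^{l}} - \pi_{2^{l-1}})h$, $l \geq 0$. Since $k - 8 = \frac{1}{2}(M + 2)$,
the solutions satisfy
$$\|Z_{l}\|_{4} \leq C2^{-l(M-2)(\theta\kappa - 1/2)}\|h\|_{k-8}.$$
By \eqref{tk}, $Z = \sum Z_{l}$ converges in $H^{4}$ and is the required solution. If $Z \in \cX$ and $L_{F}Z = 0$, then by \eqref{s3},
$\sigma_{Z}$ is orthogonal to the range of $L_{F}$. So $\sigma_{Z} = 0$, and $Z = 0$ by \eqref{s2}. This proves (i).

For (ii), solve $L_{F}Z = dF \odot \alpha$ and apply \eqref{dec} to $\alpha - dZ$.

For (iii), Hodge theory gives $u\,\omega = d\alpha$ with $\|\alpha\|_{k-8} \leq C\|u\|_{k-8}$. The map $R$ from (ii) then
solves $D_{F}R = u$, and we subtract its mean. Call the result $R_{u}$. For any $R \in H^{1}$, \eqref{sym} gives
$$|\la R, u\ra| = |\la D_{F}R, R_{u}\ra| \leq C\|D_{F}R\|_{0}\|u\|_{k-8}.$$
This proves \eqref{dual}, and hence also uniqueness.
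\epf

\noindent{\bf Proof of Theorem \ref{red}:} Let $F = \Phi(\g_{*})$.

Suppose first that $g \geq 1$. Let $\alpha$ be a smooth $\bR^{3}$-valued 1-form which is closed but not exact, and write
$\alpha = dZ + R \times dF$. Then $D_{F}R = 0$, so $R$ is constant by \eqref{dual}. Hence $\alpha = d(Z + R \times F)$ is exact,
a contradiction.

Now let $g = 0$. By Lemma \ref{incr}, there is $Y \in \cX \cap H^{k}$ with $A'_{Y} > 0$. Choose a smooth $h$ close to $L_{F}Y$ in
$H^{k-8}$, and let $F_{t} = \Phi(\g_{*} + th)$ for small $|t|$. By Lemma \ref{branch}, applied to a small multiple of $h$, this curve is
$C^{1}$ in $H^{4} \subset C^{2}$. By Proposition \ref{solve}(i),
$$\|\dot F_{0} - Y\|_{4} \leq C\|h - L_{F}Y\|_{k-8}.$$
So we may choose $h$, and then $t_{0} > 0$, such that the variation of the second fundamental form of $F_{t}$ in the direction
$\dot F_{t}$ is uniformly positive definite for $|t| \leq t_{0}$. We also require $t_{0}\|h\|_{M} \leq r$.
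From here on, constants may depend on this curve, but not on $t$.

Write $D_{t} = D_{F_{t}}$. Let $R \in H^{1}$ have mean zero, and let $\rho = R \cdot N_{t}$. By \eqref{DF} and \eqref{dual},
$$\|\rho\|_{1} \leq C(\|R\|_{0} + \|D_{t}R\|_{0}), \qquad \|\rho\|_{8-k} \leq C\|R\|_{8-k} \leq C\|D_{t}R\|_{0}.$$
By interpolation, $\|\rho\|_{0} \leq \delta\|R\|_{0} + C_{\delta}\|D_{t}R\|_{0}$ for any $\delta > 0$. Lemma \ref{mult} therefore gives
\begin{equation}\label{coer}
\la D_{\dot F_{t}}R, R\ra \geq c\|R\|_{0}^{2} - C\|D_{t}R\|_{0}^{2}.
\end{equation}

Let $u$ be smooth, with mean zero and $\|u\|_{0} = 1$. Let $R_{t}$ be the solution of $D_{t}R_{t} = u$ with mean zero, and set
$$\phi(t) = \la R_{t}, u\ra.$$
The $R_{t}$ are bounded in $H^{3}$. By compactness and uniqueness, they depend continuously on $t$ in $H^{2}$. By \eqref{sym},
$$\phi(t') - \phi(t) = \la R_{t'}, D_{t}R_{t}\ra - \la R_{t}, D_{t'}R_{t'}\ra = -\la D_{F_{t'} - F_{t}}R_{t}, R_{t'}\ra.$$
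So $\phi$ is $C^{1}$, with $\phi' = -\la D_{\dot F_{t}}R_{t}, R_{t}\ra$. Since $|\phi| \leq \|R_{t}\|_{0}$, \eqref{coer} gives the Riccati inequality
$$\phi' \leq -c\phi^{2} + C \qquad \text{on } [-t_{0}, t_{0}],$$
with $c, C$ independent of $u$.

Suppose $\phi(0) < -\sqrt{2C/c}$. Then $\phi$ decreases on $[0, t_{0}]$, and $(1/\phi)' \geq c/2$ there. As $\phi(t_{0}) < 0$,
this forces $|\phi(0)| \leq 2/(ct_{0})$. If $\phi(0) > \sqrt{2C/c}$, the same argument applies on $[-t_{0}, 0]$. In all cases,
$$|\phi(0)| \leq C' := \max\{\sqrt{2C/c},\ 2/(ct_{0})\}.$$

Thus $|\la D_{F}^{-1}u, u\ra| \leq C'\|u\|_{0}^{2}$ for all smooth $u$ of mean zero. Since $D_{F}^{-1}$ is symmetric, polarization gives
$\|D_{F}^{-1}u\|_{0} \leq C'\|u\|_{0}$. From $\la R, u\ra = \la D_{F}R, D_{F}^{-1}u\ra$ we conclude that
$$\|R\|_{0} \leq C'\|D_{F}R\|_{0}$$
for all $R \in H^{1}$ of mean zero. But $\g_{*} \in Met_{-}^{m}(S)$, so this contradicts Lemma \ref{quasi}.
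\epf

This completes the proofs of Theorem \ref{main} and Corollary \ref{cor}.

\begin{remark}\label{half}
{\rm An approximate bending of frequency $\mu$ and amplitude $\mu^{-k}$ changes the metric by roughly $\mu^{-2k}$. In
Lemma \ref{step} this has to be smaller than the available perturbations of the metric at that frequency, which have size
$\mu^{-m}$. This is the source of the restriction $k > m/2$. The same threshold appears in Bony's paralinearization \cite{Bo}.
The argument says nothing about $2 \leq k \leq m/2$. It also leaves open the case $m = k = \infty$, because there a
$C^{k}$ bound for the solutions might hold only on a set which is open in $C^{m}$ for some $m > 2k$.}
\end{remark}

\section{Generalizations}

We first consider hyperbolic space. Here the counterpart of Weyl's theorem concerns metrics on $S^{2}$ with $K > -1$, cf.~\cite{Po}.

\begin{theorem}
Let $m, k$ be as in Theorem \ref{main}. A generic metric in $Met^{m}(S)$ has no $C^{k}$ isometric immersion in $\bH^{3}$,
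unless $g = 0$ and $K > -1$.
\end{theorem}

\pf We use the Klein model. This is the unit ball of $\bR^{3}$, with metric given by the matrix $wQ$, where
$$w(x) = (1 - |x|^{2})^{-1}, \qquad Q(x) = I + w(x)\,xx^{T}.$$
Let $\widetilde\Pi(F)$ be the pullback of this metric. Add the condition $|F| \leq 1 - \Lambda^{-1}$ to the definition of $\cK$.
The Christoffel symbols of the model are $\Gamma_{ij}^{l} = w(x_{i}\delta_{j}^{l} + x_{j}\delta_{i}^{l})$, and $\partial_{i}w = 2w^{2}x_{i}$.
It follows that the linearization of $\widetilde\Pi$ is
\begin{equation}\label{pog}
\widetilde L_{F}Z = w(F)\,L_{F}(Q(F)Z).
\end{equation}
This is the infinitesimal Pogorelov map. The operator $Z \to Q(F)Z$ is an automorphism of $\cX \cap H^{s}$ for $3 \leq s \leq k$,
with bounds uniform on $\cK$. So Lemma \ref{stress} holds for $\widetilde L_{F}$, with $w(F)^{-1}\sigma_{Q(F)Z}$ in place of $\sigma_{Z}$.
The estimate \eqref{taylor} holds for $\widetilde\Pi$ on $\cK$, by Taylor's formula.

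Suppose $\widetilde\Pi(\cK)$ contains a non-empty open set of metrics with $\min K < -1$. The proofs of Proposition \ref{sard}, Lemma \ref{branch}
and Proposition \ref{solve}(i) use only the two properties just verified, and so apply to $\widetilde\Pi$. In Lemma \ref{branch}(i), we now
multiply the metric by a constant to make $-1$ a regular value of $K$. By \eqref{pog}, Proposition \ref{solve}(i) then holds for the
Euclidean operator $L_{F}$ as well, and hence so do parts (ii) and (iii).

By the formula for $\Gamma_{ij}^{l}$, the Euclidean and hyperbolic second fundamental forms of $F$ are proportional. So the Euclidean
curvature of $F$ is $K + 1$ times a positive function, and Lemmas \ref{incr} and \ref{quasi} apply. The proof of Theorem \ref{red}, with $h$ chosen
close to $\widetilde L_{F}Y$, now gives a contradiction.

Finally, the closed set $\{\min K = -1\}$ has empty interior, by scaling. If $K > -1$ and an immersion exists, then its Euclidean
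curvature is positive, so $g = 0$.
\epf

We conclude with the data $([\g], H)$. For $g \geq 1$, Anderson \cite[\S 4]{An} asks for the degree of the map $F \to ([\g], H)$,
whose Fredholm index is given there as $0$. On (unbranched) based immersions the index is in fact $-6g$, in agreement with the count for polyhedra in
the Introduction. Smale's argument \cite{Sm} then shows that the generic fiber is empty. As the problem is elliptic, this
holds directly in $C^{\infty}$.

\begin{theorem}
If $g \geq 1$, the pairs $([\g], H)$ realized by smooth immersions $S \to \bR^{3}$ form a meagre subset of the space of all
smooth pairs.
\end{theorem}

\pf Represent conformal classes by their Beltrami coefficients with respect to $\g_{0}$. Then $\Psi(F) = ([\g], H)$ is a smooth map
from the open set of immersions in $\cX \cap H^{4}$ to the Hilbert space $\mathcal Y = H^{3} \times H^{2}$.

Let $F$ be a smooth based immersion. Up to a bundle isomorphism and terms of lower order, the linearization of $\Psi$ at $F$ is
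$$dF(X) + fN \to ((\cL_{X}\g)_{0}, -\Delta f),$$
where the subscript denotes the trace-free part. The first component is the $\bar\partial$ operator on vector fields, which has real index
$6 - 6g$ by Riemann--Roch. The second has index $0$. Since the based maps have codimension $6$, $D\Psi_{F}$ is Fredholm of index $-6g$.

Choose a complement $W$ to its range, consisting of smooth pairs, so that $\dim W = \dim \ker D\Psi_{F} + 6g$. The composition of
$\Psi$ with the projection $\mathcal Y \to \mathcal Y/W$ is a submersion at $F$. So $F$ has a neighborhood $O$ which is the product of a closed ball in
$\mathcal Y/W$ and a closed ball in $\ker D\Psi_{F}$, on which this composition is the first projection. The set $\Psi(O)$ is closed, and meets each
translate of $W$ in a set of measure zero. Hence its intersection with the smooth pairs is closed and nowhere dense in $C^{\infty}$.
Countably many such neighborhoods $O$ cover the smooth based immersions.
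\epf

\end{document}
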